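\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\gz}{\mathbb Z}
\newcommand{\tz}{\mathbb T}
\newcommand{\rz}{\mathbb R}
\newcommand{\kz}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathrm W}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Prescribed spectra for quantised\\ Hamiltonian systems on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the quantum spectra of finitely differentiable Hamiltonian
systems on tori can be prescribed. If the number of degrees of freedom is
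large compared with $r$, every quantum map has an arbitrarily $C^r$-small,
$\hbar$-independent Hamiltonian perturbation whose eigenphases coincide
exactly with given, sufficiently equidistributed, sets for all small
$\hbar$ at once. In particular, an Anosov map and an integrable twist map
can have identical spectra for every $\hbar$. Moreover, random matrix
statistics fail for a Baire generic perturbation of a cat map. We also
prescribe the local spectral statistics of autonomous Hamiltonians, and show
that the exact result cannot hold for $C^\infty$ perturbations.
\end{abstract}

\section{Introduction}

A basic question of semiclassical analysis is how much of a classical
system can be read off from the spectra of its quantisation. One answer is
provided by the Gutzwiller trace formula \cite{Gut}, which recovers
periodic orbits from eigenvalues. For smooth Hamiltonians it was proven in
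\cite{DG,Mei}, and for Weyl quantised flows on the two-torus by Bolte,
Egger and Keppeler \cite{BEK}. A second answer is conjectural. On the scale
of the mean level spacing, integrable systems should have Poisson
statistics according to Berry and Tabor \cite{BT}, and chaotic systems
should have random matrix statistics according to Bohigas, Giannoni and
Schmit \cite{BGS}. In applications this dichotomy is routinely used as a
test for chaos.

The familiar exceptions to these conjectures rest on symmetry or
arithmetic. Among them are cat maps and special perturbations thereof
\cite{HB,Kea,KM}, as well as arithmetic surfaces \cite{BSS}. Sarnak
\cite{Sar} used the density of rational forms to show that a Baire generic
flat torus has no limiting statistics. There are also results that realise
arbitrary spectra. Crehan \cite{Cre} obtained any sequence of at most
exponential growth as the spectrum of an integrable oscillator; see
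\cite{BLS,Rel,EP} for related constructions and \cite{CG} for a proposal in
the chaotic case. Such realisations use either one value of $\hbar$, or a
Hamiltonian that changes with the dimension of the Hilbert space. On a
torus the problem at fixed $\hbar$ is trivial, since every hermitian matrix
is a Weyl operator \cite{BEK,Lig}. The conjectures, however, concern the
limit $\hbar\to0$ for one classical system.

We therefore ask which \emph{sequences} of spectra arise from a single
Hamiltonian. Our main result is that, for $C^r$ Hamiltonians with
$d\geq300r^2$ degrees of freedom, any sequence obeying a Weyl law with a
sufficient power saving is realised exactly, arbitrarily close to any
quantum map. As $r\geq2$ is arbitrary, the perturbation preserves robust
classical properties such as uniform hyperbolicity. In this class the
spectra do not distinguish chaos from integrability. To our knowledge it
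was not known in any class of $C^2$ Hamiltonians that spectra can be
prescribed for all small $\hbar$, or that exceptions to random matrix
statistics can be dense in an open set of Anosov maps.

Three restrictions should be kept in mind. The smoothness is finite, which
we show to be unavoidable. The dimension is large, and we have not
optimised it. Finally, we quantise with an irrational Bloch angle. Our
results do not contradict versions of the two conjectures for $C^\infty$
systems, or for almost every system in the sense of a measure.

The proof has two main ingredients. First, we move eigenvalues by adding
matrices whose Weyl symbols are uniformly small. The obvious correction, a
function of the given operator, need not have this property. Instead, we
create large degeneracies by random rounding and then lift them in random
bases. Every step is oscillatory and, on average, can only spread the
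spectrum, in loose analogy to Nash's isometric embeddings \cite{Nash}.
Second, the corrections made for one value of $\hbar$ are large
perturbations for all smaller values. We maintain a Weyl law in their
presence by adding a random potential whose averaged density of states is
exactly uniform. This exact averaging is reminiscent of the Lloyd model
\cite{Llo}.

We state the results in Section~\ref{sec:main}. Section~\ref{sec:weyl}
constructs symbols with a prescribed quantisation. The two ingredients just
described are developed in Sections~\ref{sec:move} and~\ref{sec:random},
and are combined in Section~\ref{sec:proof}. Section~\ref{sec:ex} contains
examples and the obstruction for smoother Hamiltonians. In
Appendix~\ref{app} we verify that $C^2$ Hamiltonians have the correct
classical limit.

\section{Setting and main results}
\label{sec:main}

The phase space is $\tz=\rz^{2d}/\gz^{2d}$, with points $z=(x,\xi)$. We set
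\begin{equation}
2\pi\hbar=\frac1N,\qquad D=N^d,\qquad e(t)=\exp(2\pi\ui t).
\end{equation}
The Hilbert space $\kz^D$ consists of vectors $(\psi_k)$ with
$k\in(\gz/N\gz)^d$. Weyl quantisations of $\tz$ are labelled by Bloch angles
\cite{BdB,Lig}. We fix the angle $\theta=(\sqrt2,0,\dots,0)\in\rz^d$ in the
positions, so that wave functions live on the set $X_N$ of points
$x_k=(k+\theta)/N$. The exponential $e_{mn}(x,\xi)=e(m\cdot x+n\cdot\xi)$,
$m,n\in\gz^d$, is quantised as
\begin{equation}
\label{weylexp}
\bigl(\op_N(e_{mn})\psi\bigr)_k
=e\Bigl(m\cdot\Bigl(x_k+\frac{n}{2N}\Bigr)\Bigr)\psi_{k+n}.
\end{equation}
The continuous linear extension to $f\in C(\tz)$ is given by \cite{Lig}
\begin{equation}
\label{weyl}
\op_N(f)=\frac1{(2N)^d}\sum_{a,b\in(\gz/2N\gz)^d}f(z_{ab})P_{ab},
\end{equation}
where
\begin{equation}
z_{ab}=\Bigl(\frac{a+2\theta}{2N},\frac{b}{2N}\Bigr),\qquad
(P_{ab}\psi)_k=e\Bigl(\frac{b\cdot(2k-a)}{2N}\Bigr)\psi_{a-k}.
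\end{equation}
Indeed, for $f=e_{mn}$ the sum over $b$ forces $a=2k+n$. If $f$ depends on
$x$ only, $\op_N(f)$ is diagonal with entries $f(x_k)$.

We write $\|A\|$ for the operator norm and
$\|A\|_p=(D^{-1}\tr|A|^p)^{1/p}$. A sequence of unitary matrices $U_N$ is
said to quantise a symplectic map $\Phi$ if
\begin{equation}
\label{egorov}
\lim_{N\to\infty}\bigl\|U_N^\ast\op_N(f)U_N-\op_N(f\circ\Phi)\bigr\|_2=0
\quad\text{for all } f\in C(\tz).
\end{equation}
Given unitary matrices $U_N^0$ and a real Hamiltonian $V(t,z)=V_t(z)$,
$t\in[0,1]$, we solve
\begin{equation}
\label{schr}
\ui\hbar\,\partial_tW_N(t)=\op_N(V_t)W_N(t),\qquad W_N(0)=1,
\end{equation}
and define the perturbed quantum map
\begin{equation}
U_N(V)=W_N(1)\,U_N^0.
\end{equation}
If $U_N^0$ quantises $\Phi_0$ and $V$ is of class $C^2$, then $U_N(V)$
quantises $\Phi^V\circ\Phi_0$, where $\Phi^V$ is the time-one map of $V$;
see Appendix~\ref{app}.

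The eigenphases of a unitary matrix are the numbers $\mu\in\rz/\gz$ for
which $e(\mu)$ is an eigenvalue, counted with multiplicity. The discrepancy
of a multiset $\Sigma$ of $D$ points in $\rz/\gz$ is
\begin{equation}
\disc\Sigma=\sup_{J}\Bigl|\frac{\#(\Sigma\cap J)}{D}-|J|\Bigr|,
\end{equation}
where $J$ runs over all arcs. By $\disc U$ we mean the discrepancy of the
eigenphases of $U$, which is the remainder in the Weyl law for $U$.

\begin{theorem}
\label{thm:exact}
Let $r\geq2$ and $d\geq300r^2$ be integers and let $\epsilon>0$. There is
$N_0=N_0(r,d,\epsilon)$ with the following property. For each $N$ let
$U_N^0$ be any unitary matrix on $\kz^D$, and let $\Sigma_N$ be any multiset
of $D$ points in $\rz/\gz$, subject to
\begin{equation}
\label{target}
\disc\Sigma_N\leq N^{-16r-9}\quad\text{for }N\geq N_0.
\end{equation}
Then there is one real function $V\in C^r(\rz/\gz\times\tz)$ with
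$\|V\|_{C^r}<\epsilon$ such that, for every $N\geq N_0$, the eigenphases of
$U_N(V)$ are exactly $\Sigma_N$.

If all $U_N^0$ are diagonal, $V$ can be chosen independent of $\xi$. In that
case the conclusion can also be achieved for every $N\geq1$, with the bound
on $V$ replaced by $\|V\|_{C^r}\leq C(r,d,\epsilon)$.
\end{theorem}

The mean spacing is $N^{-d}$, so \eqref{target} leaves the local statistics
completely free. We shall deduce the following two statements.

\begin{cor}
\label{cor:iso}
Let $r\geq2$ and $d\geq300r^2$. There are an Anosov map
$\Phi^V\circ\Phi_0$, with $\Phi_0$ linear and $V$ of class $C^r$, and an
integrable twist map
\begin{equation}
\label{twist}
(x,\xi)\mapsto\bigl(x,\xi-2qx-\nabla F(x)\bigr),\qquad 2q+\Hess F>0,
\end{equation}
with $q\in\gz$ and $F\in C^r(\rz^d/\gz^d)$, whose quantisations $U_N(\cdot)$
have the same eigenphases for every $N\geq1$. Here the linear maps are
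quantised in the standard way. For large $N$ the common eigenphases can be
any multisets satisfying \eqref{target}.
\end{cor}

The level spacing distribution of a unitary matrix is the empirical
distribution of the $D$ gaps between neighbouring eigenphases, multiplied
by $D$. Limits of such distributions are understood in the weak sense.

\begin{cor}
\label{cor:baire}
Let $r\geq2$ and $d\geq300r^2$, fix any sequence $U_N^0$, and let
$\mathcal V=L^1([0,1],C^r(\tz,\rz))$. For every probability measure on
$[0,\infty)$ with mean one, the level spacing distribution of $U_N(V)$
converges to this measure for a dense set of $V\in\mathcal V$. For a
residual set of $V\in\mathcal V$, every such measure is a limit point.
\end{cor}

For autonomous Hamiltonians we prescribe the spectrum up to local changes
of scale. This requires far fewer degrees of freedom.

\begin{theorem}
\label{thm:herm}
Let $r\geq2$ and $d\geq8r+5$ be integers, let $\epsilon>0$, and let
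$\gamma_1<\gamma_2<\dots$ be any real sequence. For every real
$H_0\in C^r(\tz)$ there is a real $H$ with $\|H-H_0\|_{C^r}<\epsilon$ such
that, for every $N$, the $N^d$ ordered eigenvalues of $\op_N(H)$ can be cut
into $O(N^{d-1/2})$ strings, each of the form
\begin{equation}
\label{string}
a+b\gamma_1,\ a+b\gamma_2,\ \dots,\ a+b\gamma_n,\qquad b>0.
\end{equation}
Here $a,b,n$ depend on the string. If $H_0$ is independent of $\xi$, then $H$
can be chosen so as well. For any $U_N^0$, the same decomposition holds for
the eigenphases of $U_N(V)$ with a suitable $V$, $\|V\|_{C^r}<\epsilon$.
\end{theorem}

From now on, constants implied by $\lesssim$ and $O(\cdot)$ depend only on
$r$ and $d$, unless stated otherwise. We use the abbreviations
\begin{equation}
\label{scales}
s=8r+4,\qquad \eta=N^{-s},\qquad \delta=\frac{\eta^2}{N}=N^{-16r-9},
\qquad L=d-s+1.
\end{equation}

\section{Symbols with a prescribed quantisation}
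\label{sec:weyl}

The size of the symbol of a matrix $A$ is measured by
\begin{equation}
\|A\|_\W=\max_{a,b}|\tr(AP_{ab})|.
\end{equation}
The $P_{ab}$ are hermitian and unitary. Each has at most $2^d$ non-zero
diagonal entries, so that $\|1\|_\W\leq2^d$. We first recall how
\eqref{weyl} is inverted, cf.\ \cite{HB,Lig}.

\begin{lemma}
\label{lem:inv}
If $f(z_{ab})=2^{-d}\tr(AP_{ab})$ for all $a,b$, then $\op_N(f)=A$.
Moreover, every $f\in C(\tz)$ satisfies
\begin{equation}
\label{hs}
\|\op_N(f)\|_2^2\leq N^{-2d}\sum_{a,b}|f(z_{ab})|^2\leq4^d\sup|f|^2.
\end{equation}
\end{lemma}
\begin{proof}
Adding $N$ to a component of $a$ or $b$ changes $P_{ab}$ at most by a sign.
Up to a phase, $P_{ab}P_{a'b'}$ is the shift by $a'-a$ followed by
multiplication by $e((b-b')\cdot k/N)$. Its trace vanishes unless
$(a,b)\equiv(a',b')\bmod N$. Hence the $P_{ab}$ run through an orthogonal
basis of the $D\times D$ matrices, and each element occurs $4^d$ times up to
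sign. This gives $\sum_{a,b}\tr(AP_{ab})P_{ab}=4^dDA$, which is the first
claim. The second follows from orthogonality and the Cauchy--Schwarz
inequality within each group of $4^d$ terms.
\end{proof}

The irrationality of $\theta$ enters only in the next statement. It allows
us to change the quantisation at one value of $N$ without affecting the
smaller ones.

\begin{lemma}
\label{lem:interp}
For every hermitian matrix $A$ on $\kz^{N^d}$ there is a real function
$f\in C^\infty(\tz)$, depending linearly on $A$, such that
\begin{enumerate}
\item[(i)] $\op_N(f)=A$, and $\op_M(f)=0$ for $M<N$;
\item[(ii)] $\|f\|_{C^k}\lesssim N^{4k}\|A\|_\W$ for $0\leq k\leq r$;
\item[(iii)] $\|\op_M(f)\|_1\lesssim N^{-d/2}\|A\|_\W$ for $M>N$.
\end{enumerate}
If $A$ is diagonal, there is a function of $x$ alone with these properties,
and with $\|A\|$ in place of $\|A\|_\W$.
\end{lemma}
\begin{proof}
Let $G_N$ be the grid of points $z_{ab}$. For $M\neq N$ the first
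coordinates of lifts of a point of $G_N$ and a point of $G_M$ differ by
$(p+2\sqrt2(M-N))/(2NM)$ with $p\in\gz$. Since $|p+q\sqrt2|\geq1/(4|q|)$ for
integers $p$ and $q\neq0$, their distance is at least $1/(16NM|M-N|)$. When
$M\leq N^{3/2}$ this is at least $\rho=1/(16N^4)$.

Fix a real $\varphi\in C_0^\infty((-1,1)^{2d})$ with $\varphi(0)=1$ and set
\begin{equation}
f(z)=2^{-d}\sum_{a,b}\tr(AP_{ab})\,\varphi\Bigl(\frac{z-z_{ab}}{\rho}\Bigr).
\end{equation}
The terms have disjoint supports, which gives (ii), and $\op_N(f)=A$ by
Lemma~\ref{lem:inv}. For $M\leq N^{3/2}$, $M\neq N$, the function vanishes
on $G_M$, and so $\op_M(f)=0$. For $M>N^{3/2}$ it is non-zero at no more
than $(2N(4M\rho+1))^{2d}\lesssim M^{2d}N^{-d}$ points of $G_M$. Then (iii)
follows from \eqref{hs} and $\|\cdot\|_1\leq\|\cdot\|_2$.

For diagonal $A$ we use bumps in $x$ of the same radius, with height
$A_{kk}$ at $x_k$. For $M>N^{3/2}$ the diagonal matrix $\op_M(f)$ has at
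most $(N(2M\rho+1))^d\lesssim M^dN^{-d/2}$ non-zero entries, which again
gives (iii).
\end{proof}

\section{Moving eigenvalues with small symbols}
\label{sec:move}

In this section $N\geq2$ is fixed. By Lemma~\ref{lem:interp} we can afford
perturbations with $\|A\|_\W$ somewhat smaller than $N^{-4r}$. The trivial
bound $\|A\|_\W\leq D\|A\|$ would then not allow us to move the eigenvalues
by even one mean spacing. We gain the missing factor by randomisation.

\subsection{Splitting and rounding}

Let $\Pi_1,\dots,\Pi_m$ be mutually orthogonal projections in $\kz^D$ of
ranks $n_I\geq1$. We write $A=\bigoplus A_I$ if $A$ acts as the hermitian
operator $A_I$ on the range of $\Pi_I$ and vanishes on the orthogonal
complement of these ranges.

\begin{lemma}
\label{lem:split}
Let $a_{Ij}\in[-\alpha,\alpha]$, $j=1,\dots,n_I$, and set
$\sigma_I=\sum_ja_{Ij}$. There is $A=\bigoplus A_I$ such that $A_I$ has the
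eigenvalues $a_{Ij}$ and
\begin{equation}
\Bigl\|A-\sum_I\frac{\sigma_I}{n_I}\Pi_I\Bigr\|_\W
\lesssim\alpha\sqrt{m\log N}.
\end{equation}
In particular, $\|A\|_\W\lesssim\alpha\sqrt{m\log N}+\sum_I|\sigma_I|$.
\end{lemma}
\begin{proof}
Choose $B_I$ with the given eigenvalues and let $A_I=u_IB_Iu_I^\ast$, with
independent, Haar distributed $u_I\in\mathrm U(n_I)$. Then
$\E A_I=(\sigma_I/n_I)\Pi_I$. For $P=P_{ab}$ the Hilbert--Schmidt norm of
$\Pi_IP\Pi_I$ is at most $\sqrt{n_I}$. Hence the real function
$F_I(u_I)=\tr(PA_I)$ is Lipschitz in the Hilbert--Schmidt metric, with
constant $2\alpha\sqrt{n_I}$.

In this metric $\mathrm U(n)$ satisfies a logarithmic Sobolev inequality
with constant $6/n$ \cite[Appendix]{MM}. By Herbst's argument \cite{BLM}, a
function $F$ with Lipschitz constant $\Lambda$ thus obeys
$\E\exp(t(F-\E F))\leq\exp(3t^2\Lambda^2/n)$. For $F_I$ this bound is
$\exp(12t^2\alpha^2)$, independently of $n_I$. Therefore,
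\begin{equation}
\mathbb P\bigl(|\tr(PA)-\E\tr(PA)|>y\bigr)
\leq2\exp\Bigl(-\frac{y^2}{48m\alpha^2}\Bigr).
\end{equation}
A union bound over the $(2N)^{2d}$ matrices $P_{ab}$ proves the first
claim. The second follows from $|\tr(P\Pi_I)|\leq n_I$.
\end{proof}

\begin{lemma}
\label{lem:round}
Let $\lambda_1,\dots,\lambda_m\in\rz$ and $\alpha>0$. There is
$A=\bigoplus A_I$ such that every eigenvalue of $\lambda_I+A_I$ equals
$\alpha\lfloor\lambda_I/\alpha\rfloor$ or
$\alpha\lceil\lambda_I/\alpha\rceil$, and
\begin{equation}
|\tr A_I|\leq\alpha,\qquad\|A\|_\W\lesssim\alpha\sqrt{m\log N}.
\end{equation}
\end{lemma}
\begin{proof}
Let $p_I$ be the fractional part of $\lambda_I/\alpha$. Choose independent
random integers $k_I\in\{\lfloor n_Ip_I\rfloor,\lceil n_Ip_I\rceil\}$ with
mean $n_Ip_I$. Let $k_I$ of the numbers $a_{Ij}$ equal $\alpha(1-p_I)$, and
the others $-\alpha p_I$. The sums $\sigma_I=\alpha(k_I-n_Ip_I)$ are
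independent, centred and bounded by $\alpha$. Since
$|\tr(P_{ab}\Pi_I)|\leq n_I$, Hoeffding's inequality and a union bound give
an outcome with
$\|\sum_I(\sigma_I/n_I)\Pi_I\|_\W\lesssim\alpha\sqrt{m\log N}$. We apply
Lemma~\ref{lem:split} to this outcome.
\end{proof}

The cost in Lemma~\ref{lem:round} depends on the number of \emph{distinct}
eigenvalues. Rounding reduces this number, and can then be repeated with a
coarser grid.

\begin{prop}
\label{prop:collapse}
Let $d\geq s$, let $R\geq1$ be an integer, and let $B_0$ be a hermitian
operator on a subspace of $\kz^D$ with spectrum in $[-R,R]$. There are
hermitian operators $A_1,\dots,A_L$ on this subspace, extended by zero, such
that with $B_l=B_{l-1}+A_l$,
\begin{enumerate}
\item[(i)] $A_l$ commutes with $B_{l-1}$, and
$\|A_l\|_\W\lesssim\sqrt{RN\eta\log N}$;
\item[(ii)] the spectrum of $B_L$ lies in $\eta\gz\cap[-R,R]$;
\item[(iii)] $|\tr g(B_L)-\tr g(B_0)|\lesssim RN/\eta$ for every continuous
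$g:\rz\to[0,1]$ that is affine between neighbouring points of $\eta\gz$.
\end{enumerate}
\end{prop}
\begin{proof}
In step $l$ we apply Lemma~\ref{lem:round} to the eigenspaces and
eigenvalues of $B_{l-1}$, with $\alpha_l=N^{l-1-d}$. The spectrum of $B_l$
then lies in $\alpha_l\gz\cap[-R,R]$, and $\alpha_L=\eta$. This is (ii).

The number of distinct eigenvalues of $B_{l-1}$ is at most $3RN/\alpha_l$.
For $l=1$ this holds because $D=1/\alpha_1$, and for $l>1$ because of the
previous step. Thus $\|A_l\|_\W\lesssim\sqrt{RN\alpha_l\log N}$, which gives
(i).

Since $\eta\gz\subset\alpha_l\gz$, the function $g$ is affine between
neighbouring points of $\alpha_l\gz$, with slope at most $1/\eta$ in
modulus. The bound on the traces in Lemma~\ref{lem:round} shows that in step
$l$ each eigenspace changes $\tr g$ by at most $\alpha_l/\eta$. Summing over
eigenspaces and steps gives (iii).
\end{proof}

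\subsection{Reaching a given spectrum}

Lemma~\ref{lem:split} lifts a degeneracy at little cost, provided that the
mean of the eigenvalues is preserved. We therefore have to distribute the
target points over the eigenspaces so that all the means are correct.

\begin{prop}
\label{prop:exact}
Let $d\geq3s+2$ and let $N$ be sufficiently large in terms of $r$ and $d$.
Assume that $U$ is unitary, that $\Sigma$ has $D$ points, and that both have
discrepancy at most $\delta$. Then there are hermitian matrices
$A_1,\dots,A_{L+1}$ with
\begin{equation}
\label{cost}
\|A_l\|_\W\lesssim\sqrt{N\eta\log N}=N^{-4r-3/2}\sqrt{\log N},
\end{equation}
such that $e(A_{L+1})\cdots e(A_1)U$ has the eigenphases $\Sigma$. If $U$ is
diagonal, one diagonal matrix of operator norm at most $2\delta$ can be used
instead. For fixed $\Sigma$ the matrices can be chosen as Borel functions
of $U$.
\end{prop}
\begin{proof}
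We first create degeneracies. Write $U=e(B_0)$, where $B_0$ has spectrum in
$[0,1)$, and apply Proposition~\ref{prop:collapse} with $R=1$. Then
\begin{equation}
U'=e(A_L)\cdots e(A_1)U=e(B_L)
\end{equation}
has the eigenphases $I\eta$, with multiplicities $n_I$ that are periodic in
$I$ with period $Q=1/\eta$. Define $c_I$, $I\in\gz$, by $c_0=0$ and
$c_I-c_{I-1}=n_I$. For $1\leq I\leq Q$ let $g$ be the $1$-periodic,
piecewise affine function that equals one at $\eta,\dots,I\eta$ and zero at
the other points of $\eta\gz/\gz$. Then $\tr g(B_L)=c_I$. As $g$ is an
average of indicator functions of arcs and has integral $I\eta$, we also
have $|\tr g(B_0)-I\eta D|\leq\delta D$. The assumption $d\geq3s+2$ means
that $N/\eta\leq\delta D$. Hence
\begin{equation}
\label{cum}
c_I=I\eta D+O(\delta D),\qquad n_I=\eta D+O(\delta D).
\end{equation}

Next we lift $\Sigma$ to a non-decreasing sequence $(\mu_j)_{j\in\gz}$ with
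$\mu_1,\dots,\mu_D\in[0,1)$ and $\mu_{j+D}=\mu_j+1$. The discrepancy bound
implies
\begin{equation}
\label{rigid}
|\mu_j-j/D|\leq\delta,\qquad \mu_{j+1}-\mu_j\leq3\delta.
\end{equation}
We provisionally assign the indices $c_{I-1}<j\leq c_I$ to the eigenphase
$I\eta$. By \eqref{cum} and \eqref{rigid} the mean of these $\mu_j$ is
$(I-\frac12)\eta+O(\delta)$. Choose $\tau$ such that the $Q$-periodic
sequence
\begin{equation}
w_I=\sum_{c_{I-1}<j\leq c_I}(\mu_j-I\eta-\tau)
\end{equation}
sums to zero over a period. Then $\tau=-\eta/2+O(\delta)$ and
$w_I=O(\delta\eta D)$. Consequently $w_I=t_I-t_{I-1}$ for a $Q$-periodic
sequence
\begin{equation}
\label{tI}
t_I=O(\delta D)=O(\eta^2D/N).
\end{equation}

We remove the errors $w_I$ by exchanges between neighbours. Let
$h=\lfloor\eta D/4\rfloor$. By \eqref{cum} the windows $c_I-h<j\leq c_I+h$
are disjoint. In each window we choose a set $Z_I$ of $h$ indices, assign
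these to $I\eta$, and assign the other $h$ to $(I+1)\eta$. This transfers
the amount
\begin{equation}
T_I=\sum_{j\in Z_I}\mu_j-\sum_{c_I-h<j\leq c_I}\mu_j.
\end{equation}
Move $Z_I$ from the lower half of the window to the upper half, each time
raising one index by one. By \eqref{rigid}, $T_I$ grows in steps of at most
$3\delta$ from zero to at least $h(h/D-2\delta)\geq\eta^2D/20$. In view of
\eqref{tI} we can stop at
\begin{equation}
T_I=\frac{\eta^2D}{40}-t_I+O(\delta).
\end{equation}
We do this periodically, so that $Z_{I+Q}=Z_I+D$. Let $S_I$ be the set of
indices now assigned to $I\eta$. It has $n_I$ elements, and
$S_1\cup\dots\cup S_Q$ is a complete set of residues modulo $D$. The numbers
$a_{Ij}=\mu_j-I\eta-\tau$, $j\in S_I$, satisfy
\begin{equation}
|a_{Ij}|\leq\tfrac34\eta+O(\delta)\leq\eta,\qquad
\sum_{j\in S_I}a_{Ij}=w_I+T_I-T_{I-1}=O(\delta).
\end{equation}
Lemma~\ref{lem:split}, applied to the $Q$ eigenspaces of $U'$, gives a matrix
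$A$ with $\|A\|_\W\lesssim\sqrt{\eta\log N}+\delta/\eta$. Thus
$A_{L+1}=A+\tau$ satisfies \eqref{cost}, and $e(A_{L+1})U'$ has the
eigenphases $\Sigma$.

If $U$ is diagonal we shift its $j$-th eigenphase in $[0,1)$ to $\mu_j$.
Both are within $\delta$ of $j/D$.

Finally, in either case the tuples consisting of $U$ and matrices with the
asserted properties form a compact set. Taking the lexicographically
smallest point in each fibre over $U$ gives a Borel choice.
\end{proof}

\section{Random kicks}
\label{sec:random}

Proposition~\ref{prop:exact} requires a Weyl law with a power saving. We
obtain it from random potentials, without any assumption on the dynamics.

Let $\omega$ be a real random variable with all moments finite and
\begin{equation}
\label{band}
\E\,e(t\omega)=0\quad\text{for }|t|\geq1.
\end{equation}
For instance, its density can be the squared modulus of the Fourier
transform of an $L^2$-normalised function in $C_0^\infty(-\frac12,\frac12)$.
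Fix $\chi\in C_0^\infty((-1,1)^d)$ with $0\leq\chi\leq1$ and $\chi=1$ on
$[-\frac12,\frac12]^d$. For $K\geq2$ and $c\in(\gz/K\gz)^d$ let $\chi_{K,c}$
be the periodisation of $\chi(Kx-c)$. For fixed $K$ every point lies in at
most $2^d$ of the supports. With independent copies $\omega_{K,c}$ of
$\omega$ we set
\begin{equation}
\label{vK}
v_K(x)=\sum_c\omega_{K,c}\,\chi_{K,c}(x).
\end{equation}
We shall use that unitary matrices $Y,Y'$ satisfy, by telescoping,
\begin{equation}
\label{tele}
D^{-1}|\tr Y^n-\tr Y'^n|\leq n\|Y-Y'\|_1.
\end{equation}

\begin{lemma}
\label{lem:kick}
Let $U_1,U_2$ be fixed unitary matrices, let $2\leq K\leq N$ and
$\sigma\geq1$, and set $Y=U_1\,e(-\sigma\op_N(v_K))\,U_2$. Then, for all
$n\geq1$,
\begin{equation}
\E\,|D^{-1}\tr Y^n|\lesssim nK^{-d/2}.
\end{equation}
\end{lemma}
\begin{proof}
Expanding the matrix product shows that $\tr Y^n$ is a linear combination,
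with deterministic coefficients, of the terms
\begin{equation}
\prod_ce\Bigl(-\sigma\omega_{K,c}\sum_{i=1}^n\chi_{K,c}(x_{k_i})\Bigr).
\end{equation}
In each term there is a $c$ with $\chi_{K,c}(x_{k_1})=1$. Since
$\chi\geq0$, the corresponding factor has mean zero by \eqref{band}. Hence
$\E\tr Y^n=0$.

Changing one variable $\omega_{K,c}$ changes $O(DK^{-d})$ entries of the
diagonal unitary matrix $e(-\sigma\op_N(v_K))$. By \eqref{tele} this changes
$D^{-1}\tr Y^n$ by $O(nK^{-d})$. There are $K^d$ variables, and so the
Efron--Stein inequality \cite{BLM} bounds the variance by $O(n^2K^{-d})$.
\end{proof}

\section{Construction of the Hamiltonians}
\label{sec:proof}

We treat the values of $N$ in increasing order. The corrections depend on
the random potential, and this dependence has to be controlled before
Lemma~\ref{lem:kick} can be applied. We arrange that the early corrections
do not see the relevant random variables, whereas the later ones are
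negligible in trace norm.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $K(N)$ be the largest power of two with $K(N)^{r+1}\leq N$. The large
integer $N_0$ will be fixed at the end, and we put $K_0=K(N_0)$.

We begin with the random part. Let $\tilde v_K$ be obtained from \eqref{vK}
by omitting all $c$ for which the support of $\chi_{K,c}$ meets some $X_M$
with $M<\sqrt K$. This omits $O(K^{(d+1)/2})$ terms. Define
\begin{equation}
v=\sum_{K=2^j\geq K_0}K^{-r-1}\tilde v_K.
\end{equation}
Since $\E\max_c|\omega_{K,c}|\leq(K^d\,\E\omega^{2d})^{1/(2d)}\lesssim\sqrt K$,
the series almost surely converges in $C^r$, and
\begin{equation}
\label{vsmall}
\E\|v\|_{C^r}\lesssim K_0^{-1/2}.
\end{equation}

Each correction gets its own time interval. We divide
$(1-\frac1{N+1},1-\frac1{N+2})$ into $L+1$ equal parts. In the $l$-th part
we choose a smooth bump function $\beta_{N,l}$ with integral one and
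$|\beta_{N,l}^{(j)}|\lesssim N^{2+2j}$ for $j\leq r$. We also fix
$\beta\in C_0^\infty(0,\frac12)$ with integral one. The Hamiltonian will be
\begin{equation}
\label{V}
V(t,z)=\beta(t)v(x)+\sum_{N\geq N_0}\sum_{l=1}^{L+1}\beta_{N,l}(t)f_{N,l}(z).
\end{equation}
We call the terms with index $N$ the $N$-th stage. As the supports in time
are disjoint, a term with spatial factor $f$ contributes the factor
$e(-N\op_N(f))$ to $W_N(1)$, and later terms stand further to the left.

Suppose that the stages $M<N$ have been defined. Let $Y_N$ be the matrix
$U_N(\cdot)$ for the Hamiltonian made up of $\beta v$ and these stages. If
\begin{equation}
\label{good}
\disc Y_N\leq N^{-16r-9},
\end{equation}
we apply Proposition~\ref{prop:exact} to $Y_N$ and $\Sigma_N$, and let
$f_{N,l}$ be the function that Lemma~\ref{lem:interp} associates with
$-A_l/N$. Otherwise we set $f_{N,l}=0$. All these functions depend
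measurably on the $\omega_{K,c}$. By Lemma~\ref{lem:interp}(i) the stages
$M>N$ do not affect $U_N(V)$. Thus \eqref{good} implies that
\begin{equation}
U_N(V)=e(A_{L+1})\cdots e(A_1)Y_N
\end{equation}
has the eigenphases $\Sigma_N$.

From \eqref{cost} and Lemma~\ref{lem:interp}(ii) we obtain
\begin{equation}
\label{stagesmall}
\|\beta_{N,l}f_{N,l}\|_{C^r}\lesssim N^{2+4r}N^{-1}N^{-4r-3/2}\sqrt{\log N}
=N^{-1/2}\sqrt{\log N}.
\end{equation}
The terms have disjoint supports, so that \eqref{V} converges in
$C^r(\rz/\gz\times\tz)$, and the double sum has norm
$O(N_0^{-1/2}\sqrt{\log N_0})$.

It remains to estimate the probability of \eqref{good}. Fix $N\geq N_0$ and
let $K=K(N)$. Define $Y'_N$ in the same way as $Y_N$, but delete the stages
$M\geq\sqrt K$ and, in the term $\beta v$, replace $\tilde v_K$ by $v_K$. By
induction, the $M$-th stage is determined by the values of $v$ on the sets
$X_{M'}$ with $M'\leq M$. For $M<\sqrt K$ the function $\tilde v_K$ vanishes
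on these sets. Hence the stages kept in $Y'_N$ do not depend on the
variables $\omega_{K,c}$. We condition on all $\omega_{K',c}$ with
$K'\neq K$ and apply Lemma~\ref{lem:kick} with $\sigma=NK^{-r-1}\geq1$. This
gives
\begin{equation}
\label{Yprime}
\E\,|D^{-1}\tr Y_N'^{\,n}|\lesssim nK^{-d/2}.
\end{equation}

Replacing $\tilde v_K$ by $v_K$ changes a fraction $O(K^{(d+1)/2}K^{-d})$ of
the entries of a diagonal unitary matrix. The matrices used in the $M$-th
stage satisfy $\|A_l\|_\W\lesssim1$, and so Lemma~\ref{lem:interp}(iii)
gives, for $M<N$,
\begin{equation}
\|e(-N\op_N(f_{M,l}))-1\|_1\leq2\pi N\|\op_N(f_{M,l})\|_1
\lesssim NM^{-1-d/2}.
\end{equation}
For every outcome we therefore have
\begin{equation}
\label{YY}
\|Y_N-Y'_N\|_1\lesssim K^{(1-d)/2}+N\sum_{M\geq\sqrt K}M^{-1-d/2}
\lesssim NK^{-d/4}.
\end{equation}
Now $K>\frac12N^{1/(r+1)}$ and $d\geq300r^2\geq4(r+1)(32r+23)$, so that
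$NK^{-d/4}\lesssim N^{-32r-22}$. Combining \eqref{tele}, \eqref{Yprime} and
\eqref{YY} yields
\begin{equation}
\E\,|D^{-1}\tr Y_N^n|\lesssim nN^{-32r-22}.
\end{equation}
The Erd\H os--Tur\'an inequality \cite{KN} states that, for every
$m\geq1$,
\begin{equation}
\disc Y_N\lesssim\frac1m+\sum_{n=1}^m\frac{|D^{-1}\tr Y_N^n|}{n}.
\end{equation}
With $m=N^{16r+11}$ we find $\E\disc Y_N\lesssim N^{-16r-11}$. By Markov's
inequality, \eqref{good} fails with probability $O(N^{-2})$.

Together with \eqref{vsmall} this shows that, with probability
$1-O(N_0^{-1}+K_0^{-1/4})$, the condition \eqref{good} holds for all
$N\geq N_0$ and $\|v\|_{C^r}\leq K_0^{-1/4}$. None of the constants depends
on $U_N^0$ or $\Sigma_N$. For sufficiently large $N_0=N_0(r,d,\epsilon)$ such
an outcome exists and satisfies $\|V\|_{C^r}<\epsilon$. This proves the
first assertion.

If all $U_N^0$ are diagonal, we use the diagonal versions of
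Lemma~\ref{lem:interp} and Proposition~\ref{prop:exact}. Every $Y_N$ is then
diagonal, $V$ is independent of $\xi$, and the estimates are unchanged. In
this case we may also include a stage for each $N<N_0$, which shifts the
ordered eigenphases of $Y_N$ to $\Sigma_N$ by a diagonal matrix of norm at
most one. The estimate \eqref{YY} remains valid, and these finitely many
stages have $C^r$ norms bounded in terms of $r,d$ and $N_0$.
\end{proof}

For the second theorem no Weyl law is needed.

\begin{proof}[Proof of Theorem~\ref{thm:herm}]
We construct $H=H_0+\sum_{N\geq N_0}f_N$. Let $R=\lceil N^{1/4}\rceil$, and
let $B_0$ be the restriction of $\op_N(H_0+\sum_{M<N}f_M)$ to its spectral
subspace for $[-R,R]$. We apply Proposition~\ref{prop:collapse}. To each
eigenvalue $\lambda_I\in(-R,R)$ of $B_L$, of multiplicity $n_I$, we attach
the numbers
\begin{equation}
\label{pattern}
a_{Ij}=b_I\Bigl(\gamma_j-\frac{\gamma_1+\dots+\gamma_{n_I}}{n_I}\Bigr),
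\qquad j=1,\dots,n_I,
\end{equation}
where $b_I>0$ is so small that $|a_{Ij}|\leq\eta/3$. They sum to zero, and
there are at most $2R/\eta$ such eigenvalues. Lemma~\ref{lem:split} provides
a matrix $A_{L+1}$ with $\|A_{L+1}\|_\W\lesssim\sqrt{R\eta\log N}$. Let $f_N$
be the function that Lemma~\ref{lem:interp} associates with
$A_1+\dots+A_{L+1}$. Then
\begin{equation}
\|f_N\|_{C^r}\lesssim N^{4r}\sqrt{RN\eta\log N}\lesssim N^{-11/8}\sqrt{\log N}.
\end{equation}
This is summable, and $\|H-H_0\|_{C^r}<\epsilon$ for large $N_0$.

The functions $f_M$ with $M>N$ do not affect $\op_N(H)$. Its spectrum in
$(-R,R)$ therefore consists of at most $2R/\eta\lesssim N^{d-3/4}$ strings
\eqref{string}, which lie in disjoint intervals. By \eqref{hs} there are
$O(DR^{-2}\sup|H|^2)$ other eigenvalues, and we count these as strings of
length one. This proves the first claim, with a constant that may depend on
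$H$ and $N_0$.

If $H_0$ depends on $x$ only, we round each diagonal entry in $[-R,R]$ to a
nearest point of $\eta\gz$ and then add the numbers \eqref{pattern}. The
total change is diagonal and has norm at most $\eta$, so that the diagonal
version of Lemma~\ref{lem:interp} applies.

For eigenphases we use \eqref{V} with $v=0$. In the $N$-th stage we apply
Proposition~\ref{prop:collapse} with $R=1$ to $Y_N=e(B_0)$, and then split
each eigenspace of $e(B_L)$ according to \eqref{pattern}. The bounds
\eqref{cost} and \eqref{stagesmall} hold as before, and there are at most
$1/\eta\leq N^{d-1}$ strings.
\end{proof}

\section{Examples and limitations}
\label{sec:ex}

We first specify the linear maps in Corollary~\ref{cor:iso}. Let $\Phi_0$
be the product of $d$ copies of the cat map
$\bigl(\begin{smallmatrix}2&1\\3&2\end{smallmatrix}\bigr)$, and let $U_N^0$
be the tensor power of its Hannay--Berry quantisation \cite{HB}. For the
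shear $(x,\xi)\mapsto(x,\xi-2qx)$ we take the diagonal matrix with entries
$e(-q|k|^2/N)$. At Bloch angle zero both intertwine the Weyl operators
exactly. Our Bloch angle multiplies \eqref{weylexp} by $e(m\cdot\theta/N)$,
which tends to one. Hence \eqref{egorov} holds for exponentials, and by
\eqref{hs} for all continuous functions.

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
Anosov maps form a $C^1$-open set \cite{KH}. We may thus fix $\epsilon$ such
that $\Phi^V\circ\Phi_0$ is Anosov whenever $\|V\|_{C^r}<\epsilon$.
Theorem~\ref{thm:exact} gives such a $V$ with prescribed eigenphases for
$N\geq N_0$. Let $\Sigma_N$ now denote the eigenphases of this quantum map
for all $N\geq1$. The last part of Theorem~\ref{thm:exact}, applied to the
shear, gives a Hamiltonian $V'(t,x)$ that reproduces all $\Sigma_N$. The
classical map is \eqref{twist} with $F=\int_0^1V'_t\,\ud t$. The bound on
$\|F\|_{C^r}$ does not depend on $q$, and so $2q+\Hess F>0$ for large $q$.
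\end{proof}

One may, for example, choose $\Sigma_N=\{j/D\}$. The quantised Anosov map
then satisfies
\begin{equation}
\tr U_N(V)^n=0,\qquad 0<n<N^d,\quad N\geq N_0,
\end{equation}
although it has exponentially many non-degenerate periodic points. Its
traces contain no periodic-orbit contributions at all. Typical samples of
$D$ independent points, and of the circular unitary ensemble \cite{MM}, have
discrepancy $O(N^{-d/2}\log N)$ and are admissible as well. The first choice
gives an Anosov map with Poisson statistics, and the second an integrable
twist map with random matrix statistics.

\begin{proof}[Proof of Corollary~\ref{cor:baire}]
Let $\nu$ be a probability measure on $[0,\infty)$ with mean one. The
averages of its quantile function over $N$ equal subintervals of $[0,1]$ have
sum $N$, and their empirical distribution tends to $\nu$. We repeat these
numbers $N^{d-1}$ times and use them, divided by $D$, as the gaps of
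$\Sigma_N$. This multiset is invariant under rotation by $N^{1-d}$, so that
$\disc\Sigma_N\leq2N^{1-d}$.

Hamiltonians $V_1$ that vanish on some interval $[1-a,1]$ are dense in
$\mathcal V$. We apply Theorem~\ref{thm:exact} with $U_N(V_1)$ in place of
$U_N^0$, and add $a^{-1}V((t-1+a)/a,z)$ to $V_1$ on $[1-a,1]$. This rescaling
changes neither the propagator of $V$ nor its norm in $\mathcal V$. The first
claim follows.

At fixed $N$ the level spacing distribution depends continuously on
$V\in\mathcal V$. For given $\nu$ and $k$, consider the set of $V$ for which
it is at L\'evy distance less than $1/k$ from $\nu$ for some $N\geq k$. This
set is open, and it is dense by the first claim. We intersect these sets over
all $k$ and a countable dense set of measures $\nu$.
\end{proof}

For the cat map, a ball around zero in $\mathcal V$ consists of Anosov maps.
A Baire generic member of this ball has no limiting level spacing
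distribution.

Theorem~\ref{thm:herm} is conveniently expressed through ratios of
consecutive gaps \cite{OH}, which need no unfolding. All but $o(N^d)$
eigenvalues lie in strings of length at least $N^{1/4}$. Hence the joint
empirical distribution of any fixed number of consecutive ratios has the same
limit as for $\gamma_1,\dots,\gamma_n$, $n\to\infty$, whenever that limit
exists. From $21$ degrees of freedom on, Poisson and random matrix ratio
statistics thus both occur densely among autonomous $C^2$ Hamiltonians. Both
also occur densely among the integrable Hamiltonians $H(x)$.

We finally show that the Hamiltonian in Theorem~\ref{thm:exact} cannot be
arbitrarily smooth in a given dimension.

\begin{prop}
\label{prop:limit}
Let $d\geq1$ and $k\geq3d+5$, and fix any sequence $U_N^0$. There are sets
$\Sigma_N$ with $\disc\Sigma_N\leq2N^{-d}$ such that, for every real
$V\in C^k([0,1]\times\tz)$, the eigenphases of $U_N(V)$ differ from
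$\Sigma_N$ for all large $N$.
\end{prop}
\begin{proof}
Consider the $2^D$ sets $\{(j+b_j/4)/D;\ j=1,\dots,D\}$ with
$b_j\in\{0,1\}$. They have discrepancy at most $2/D$. The Hausdorff distance
between the spectra of two unitary matrices is bounded by the norm of their
difference. Matrices realising two different sets are therefore at least
$|e(1/(4D))-1|\geq1/D$ apart. On the other hand, Duhamel's formula and
\eqref{hs} give
\begin{equation}
\|U_N(V)-U_N(V')\|\leq2\pi N\,2^d\sqrt D\,\sup|V-V'|.
\end{equation}
Hence a family of Hamiltonians of diameter $\alpha=cN^{-1-3d/2}$ in the
supremum norm, with $c=c(d)$ small, realises at most one of the sets.

By \cite{KT}, the ball of radius $B$ in $C^k([0,1]\times\tz)$ is covered by
$\exp(C(B/\alpha)^{(2d+1)/k})$ families of diameter $\alpha$, where
$C=C(k,d)$. Since $(1+3d/2)(2d+1)<kd$, this number is $\exp(o(D))$ for
$B=\log N$. For large $N$ we can thus choose a set $\Sigma_N$ that is not
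realised by any $V$ with $\|V\|_{C^k}\leq\log N$.
\end{proof}

The largest smoothness for which spectra can be prescribed exactly thus lies
between a multiple of $\sqrt d$ and a multiple of $d$. We do not know its
true order.

\appendix
\section{The classical limit for $C^2$ Hamiltonians}
\label{app}

The usual proofs of Egorov's theorem need a number of derivatives that grows
with $d$. In the form \eqref{egorov} two derivatives are sufficient.

\begin{lemma}
Let $V\in L^1([0,1],C^2(\tz,\rz))$. Then the solution $W_N(1)$ of
\eqref{schr} quantises $\Phi^V$.
\end{lemma}
\begin{proof}
Put $w=(n,-m)/(2N)$. From \eqref{weylexp} one obtains
\begin{equation}
[\op_N(f),\op_N(e_{mn})]
=\op_N\bigl(e_{mn}\,(f(\cdot-w)-f(\cdot+w))\bigr),
\end{equation}
first for exponentials $f$ and then, by \eqref{weyl}, for all continuous
$f$. Let $\mathcal L_t=\partial_\xi V_t\cdot\partial_x-
\partial_xV_t\cdot\partial_\xi$. For a trigonometric polynomial $g$ of degree
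at most $K$, a Taylor expansion and \eqref{hs} give
\begin{equation}
\Bigl\|\frac\ui\hbar[\op_N(V_t),\op_N(g)]-\op_N(\mathcal L_tg)\Bigr\|_2
\leq\frac{C_K}{N}\|V_t\|_{C^2}\sup|g|.
\end{equation}

By \eqref{hs} it suffices to prove \eqref{egorov} for $f\in C^1(\tz)$. Let
$f_t$ solve $\partial_tf_t+\mathcal L_tf_t=0$ with $f_1=f$. This family is
bounded in $C^1$, and $f_0=f\circ\Phi^V$. Let $g_t=\mathcal F_Kf_t$ be its
Fej\'er mean of order $K$. Differentiating $W_N(t)^\ast\op_N(g_t)W_N(t)$ and
integrating over $t$, we find
\begin{equation}
\begin{split}
&\limsup_{N\to\infty}\|W_N(1)^\ast\op_N(g_1)W_N(1)-\op_N(g_0)\|_2\\
&\qquad\leq2^d\int_0^1\sup\bigl|\mathcal L_t\mathcal F_Kf_t
-\mathcal F_K\mathcal L_tf_t\bigr|\,\ud t.
\end{split}
\end{equation}
As $K\to\infty$ the integrand tends to zero, and it is bounded by a constant
times $\|V_t\|_{C^1}$. Moreover, $g_0\to f_0$ and $g_1\to f_1$ uniformly.
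Dominated convergence and \eqref{hs} complete the proof.
\end{proof}

\end{document}
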